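\documentclass[a4paper,oneside,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper,vmargin={3.5cm,3.5cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage[english]{babel}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{\textsc{The critical gauge for the points hit by a continuous semimartingale is} $r^2\log^2(1/r)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The points that a continuous semimartingale in $\R^d$ hits with positive probability are shown to form a null set for the Hausdorff gauge $r^2\log^a(1/r)$ whenever $a<2$, and this can fail for every $a>2$. For planar martingales with ellipticity ratio $K$ the critical value of $a$ is $2K/(K-1)$.
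\end{abstract}

\section{Introduction}
Let $X$ be a continuous semimartingale in $\R^d$, $d\geq2$. The set of its \emph{non-polar points} is
$$N(X)=\big\{x\in\R^d:\ \P(X_t=x\mbox{ for some }t\geq0)>0\big\}.$$
How large can this set be? We write $\cH_a$ for the Hausdorff measure with gauge $r^2\log^a(1/r)$, so that $\cH_0$ is the usual two-dimensional measure. The answer does not depend on $d$:

\begin{theorem}\label{main}
If $a<2$, then $\cH_a(N(X))=0$ for every continuous semimartingale $X$ in $\R^d$. If $a>2$, then $\cH_a(N(X))>0$ for some continuous martingale $X$ in the plane.
\end{theorem}

In the plane we can also measure the effect of ellipticity. Let $\cA_K$ be the set of positive definite symmetric $2\times2$ matrices of trace one whose eigenvalues are within a factor $K$ of each other. A planar continuous local martingale is \emph{$K$-elliptic} if its bracket satisfies $d\langle X\rangle_t=a_t\,d\tr\langle X\rangle_t$ with $a_t\in\cA_K$.

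\begin{theorem}\label{elliptic}
Let $K>1$. If $a<\frac{2K}{K-1}$, then $\cH_a(N(X))=0$ for every $K$-elliptic planar local martingale $X$. If $a>\frac{2K}{K-1}$, then $\cH_a(N(X))>0$ for some $K$-elliptic planar martingale $X$.
\end{theorem}

Here is some context for these statements. L\'evy \cite{Levy} proved that planar Brownian motion does not hit points. This property is fragile. The radial operator of Gilbarg and Serrin \cite{GS}, whose radial coefficient is $K$ times its tangential one, generates a diffusion whose modulus is a Bessel process of dimension $1+1/K$, and which therefore hits the origin for every $K>1$. By Theorem \ref{elliptic}, an arbitrarily small anisotropy can even produce a set of non-polar points of Hausdorff dimension two. In the other direction, counting the oscillations of size $\varepsilon$ of the path shows that $N(X)$ is always $\sigma$-finite for $\cH_0$. This says nothing in the plane, and we know of no better general bound in the literature.

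By Fubini's theorem, Theorem \ref{main} implies that the range of every planar continuous semimartingale has zero area. Some condition on the drift is needed for this, since Antunovi\'c, Peres and Vermesi \cite{APV} showed that Brownian motion plus a continuous function can be space-filling. The closest earlier results that we know of concern the range of lattice martingales. Menshikov and Popov \cite{MP} bound it from below under uniform ellipticity, and Angel, Holmes and Ram\'irez \cite{AHR} use martingale arguments to bound the range of the planar balanced excited walk by $O(n/\sqrt{\log\log n})$. The size of the range alone does not explain our exponent: it takes about $\varepsilon^{-2}/\log(1/\varepsilon)$ balls of radius $\varepsilon$ to cover a Brownian path in the plane, and about $\varepsilon^{-2}$ when $d\geq3$.

\section{Proof}
We compare two bounds on the number of visits of $X$ to a small rectangle. During one visit, a planar semimartingale passes within relative distance $2^{-J}$ of only a fraction $O(1/J)$ of the rectangle (Lemma \ref{sausage}). About $J$ visits are thus needed to approach a fixed proportion of its points. But Alexandrov's inequality (Lemma \ref{alex}) allows $J$ visits only on a set of area about $J^{-2}$. As $X$ may be degenerate, the rectangles have to be stretched in the direction in which it moves most. In higher dimensions we run this argument in thin slabs at several scales, and then average over the direction of the slabs. The examples are built from nested copies of the Gilbarg--Serrin operator.

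Let $V$ be the finite variation part of $X$, and $|V|$ its total variation process. Call $X$ \emph{tame} if it is constant after a bounded time and $X$, $\langle X\rangle$ and $|V|$ are bounded. Its range $\Gamma(X)$ is then compact, and we put
$$v(X)=1+\E|V|_\infty,\qquad A_X(G)=\E\int_0^\infty\mathbf 1_G(X_t)\,d\langle X\rangle_t .$$
Thus $A_X$ is a measure with values in the positive semidefinite matrices. On such matrices of size two, $\sqrt{\det}$ and $\det$ are monotone and superadditive, and
\begin{equation}\label{amgm}
\tr(HH')\geq2\sqrt{\det H\det H'}.
\end{equation}
For $G\subset\R^2$ we write $|G|$ for its area and $G^\varepsilon$ for its closed $\varepsilon$-neighbourhood, and $D_r$ is the open disc of radius $r$ about the origin. The symbol $\lesssim$ denotes inequality up to a constant factor.

\paragraph{Two planar estimates.}
In the next two lemmas $Y$ is a tame semimartingale with values in $[-3,3]^2$, and the constants are absolute. We use two facts on the Monge--Amp\`ere equation in a disc $\Omega$.
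\begin{itemize}
\item If $f$ is smooth and positive on $\overline\Omega$, there is a convex $u\in C^\infty(\overline\Omega)$ with $\det\nabla^2u=f$ in $\Omega$ and $u=0$ on $\partial\Omega$, see \cite{CNS}.
\item Suppose moreover that $1/2\leq f\leq1$. Let $U$ be the cofactor matrix of $\nabla^2u$, let $g$ be the Green function of $-\tr(U\nabla^2)$ in a disc $\Omega'\Subset\Omega$, and let
$$\Sigma(x,t)=\{y:\ u(y)-u(x)-\nabla u(x)\cdot(y-x)<t\}.$$
If $t<1/4$ and $\Sigma(x,\sqrt t)\Subset\Omega'$, then $g(y,x)\gtrsim\log(1/t)$ for all $y\in\Sigma(x,t)$. This is due to Le \cite[Theorem 1.1(i)]{Le}, and rests on the Harnack inequality of Caffarelli and Guti\'errez \cite{CG}.
\end{itemize}

\begin{lemma}\label{sausage}
For $0<\varepsilon\leq1/2$ we have $\E|\Gamma(Y)^\varepsilon|\lesssim v(Y)/\log(1/\varepsilon)$.
\end{lemma}

\begin{proof}
After scaling we may suppose that $Y$ stays in $D_1$, and the claim is trivial unless $\varepsilon\leq1/16$. Consider the closed squares $Q$ of the grid $\varepsilon\Z^2$ that meet $D_1$. Put $\beta=1/400$, and choose smooth functions $0\leq\chi_Q\leq\beta$, supported in the interior of $Q$, with $\int\chi_Q\geq\beta\varepsilon^2/2$. For a set $I$ of squares, let $u_I$ be the convex solution of
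$$\det\nabla^2u_I=1-\sum_{Q\in I}\chi_Q\quad\mbox{in }D_4,\qquad u_I=0\quad\mbox{on }\partial D_4 .$$
We have $u_\varnothing=(|x|^2-16)/2$, and $u_\varnothing\leq u_I\leq\sqrt{1-\beta}\,u_\varnothing$ by the comparison principle. Hence $0\leq u_I-u_\varnothing\leq1/50$. Bounding directional derivatives by difference quotients of step $1/5$, we get $|\nabla u_I(x)-x|\leq1/5$ on $D_2$. So for $x\in D_2$ the function $f_x(y)=u_I(y)-u_I(x)-\nabla u_I(x)\cdot(y-x)$ satisfies
$$f_x(y)\geq\tfrac12|y-x|^2-\tfrac15|y-x|-\tfrac1{50}>\tfrac14\qquad\mbox{if }|y-x|\geq1,$$
whereas for $x,y$ in the same square
$$f_x(y)\leq\big(\nabla u_I(y)-\nabla u_I(x)\big)\cdot(y-x)\leq\big(\sqrt2\,\varepsilon+\tfrac25\big)\sqrt2\,\varepsilon<\varepsilon .$$
Le's theorem therefore applies to every $u_I$ with $\Omega'=D_{7/2}$ and $t=\varepsilon$. It gives $g(y,x)\gtrsim\log(1/\varepsilon)$ whenever $x$ and $y$ lie in the same square.

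We claim that adding a square $Q\notin I$ raises the solution on that square:
\begin{equation}\label{jump}
u_{I\cup\{Q\}}-u_I\gtrsim\varepsilon^2\log(1/\varepsilon)\qquad\mbox{on }Q .
\end{equation}
The difference $h=u_{I\cup\{Q\}}-u_I$ is non-negative by comparison. Let $f=\det\nabla^2u_I$, and let $U$ and $g$ be associated with $u_{I\cup\{Q\}}$. By \eqref{amgm},
$$-\tr(U\nabla^2h)\geq2\sqrt{f(f-\chi_Q)}-2(f-\chi_Q)\geq\chi_Q/2 .$$
The maximum principle gives $h(y)\geq\frac12\int g(y,x)\chi_Q(x)\,dx$ in $\Omega'$, which proves \eqref{jump}.

Now list the squares in the order in which $Y$ hits them, breaking ties by a fixed rule. Let $\tau_k$ be the hitting time of the $k$th square and $I_k$ the set of the first $k$ squares. Here $\tau_0=0$, and if fewer than $k$ squares are hit we put $\tau_k=\infty$ and $I_k=I_{k-1}$. The function $u_{I_k}$ is known at time $\tau_k$, it is convex, and its gradient is at most $2$ on $D_1$. By It\^o's formula,
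$$\E\big[u_{I_k}(Y_{\tau_{k+1}})-u_{I_k}(Y_{\tau_k})\big]\geq-2\,\E\big[|V|_{\tau_{k+1}}-|V|_{\tau_k}\big],$$
where $V$ is the finite variation part of $Y$. Add up these increments and the jumps $(u_{I_k}-u_{I_{k-1}})(Y_{\tau_k})$. The sum telescopes, and is at most $8$ because $-8\leq u_I\leq0$. By \eqref{jump}, the expected number of squares hit is $\lesssim v(Y)/(\varepsilon^2\log(1/\varepsilon))$. Each of them accounts for an area at most $9\varepsilon^2$ in $\Gamma(Y)^\varepsilon$.
\end{proof}

The second estimate is obtained by the method of Alexandrov and Krylov \cite[Chapter 2]{Kry}. The determinant is taken after averaging, as in Serre's inequality \cite{Ser}.

\begin{lemma}\label{alex}
For every parallelogram $W\subset[-1,1]^2$ centred at the origin,
$$\int_{\R^2}\det A_Y(x+W)\,dx\lesssim v(Y)^2|W|^2 .$$
\end{lemma}

\begin{proof}
Let $\xi$ be uniform in $W$ and independent of everything else. The process $Y+\xi$ stays in $D_6$, and $A_{Y+\xi}$ has density $H(x)=A_Y(x+W)/|W|$. Given a smooth $f>0$ on $\overline{D_7}$, let $u$ be the convex solution of $\det\nabla^2u=f^2$ that vanishes on $\partial D_7$. Alexandrov's maximum principle gives $|u|\lesssim\|f\|_2$, and so $|\nabla u|\lesssim\|f\|_2$ on $D_6$ by convexity. By \eqref{amgm} and It\^o's formula for $u(Y+\xi)$,
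$$\int f\sqrt{\det H}\leq\frac12\int\tr(H\nabla^2u)\lesssim v(Y)\|f\|_2 .$$
The lemma follows by duality.
\end{proof}

\paragraph{Visits to a cell.}
We return to $X$. Stop it when $t+|X_t|+\tr\langle X\rangle_t+|V|_t$ reaches $k$, and replace it by $0$ on the event $|X_0|\geq k$. Every point of $N(X)$ is non-polar for one of the resulting processes. For the upper bounds we may therefore suppose that $X$ is tame and, after scaling, that it stays in the unit ball. It is then enough to treat the set
$$F=\{x:\ \P(x\in\Gamma(X))\geq\theta\}$$
for a fixed $\theta>0$. This set is compact, by Fatou's lemma and the compactness of $\Gamma(X)$. Write $A=A_X$, let $A'$ be its upper left $2\times2$ block, and let $\pi$ be the projection on the first two coordinates. Define two finite measures by
$$\nu(G)=\E\int_0^\infty\mathbf 1_G(X_t)\,d|V|_t+\P(X_\infty\in G),\qquad\rho=\tr A+\nu .$$
From now on constants may depend on $d$, $\theta$, an upper bound for $\rho(\R^d)$, and the exponents that we fix. In particular they do not change when $X$ is rotated.

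A \emph{cell} $C$ is the product of a closed rectangle $\pi C\subset\R^2$ of any orientation, called its base, and of a closed cube in $\R^{d-2}$. We require its side lengths $\ell_1,\dots,\ell_d$ to be at most $2$, and we denote the smallest of them by $\ell(C)$. Let $e_1,\dots,e_d$ be unit vectors along the sides, and let $2C$ and $3C$ be the dilates of $C$ about its centre. The quantity
$$n(C)=\sum_{i=1}^d\frac{e_i\cdot A(3C)e_i}{\ell_i^2}+\frac{\nu(3C)}{\ell(C)}$$
will control the expected number of visits to $C$.

\begin{lemma}\label{cell}
Let $C$ be a cell and $0<s\leq\ell(C)/6$.
\begin{itemize}
\item[(a)] If $C$ meets $F$, then $n(C)\gtrsim1$.
\item[(b)] $|\pi(F\cap C)^s|\lesssim|\pi C|\,n(C)/\log(\ell(C)/s)$.
\item[(c)] $\sum_Q\det A'\big(2C\cap\pi^{-1}(3Q)\big)\lesssim s^2|\pi C|\,n(C)^2$, where $Q$ runs over the squares of $s\Z^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z$ be the image of $X$ under the affine map that sends $C$ to $[-1,1]^d$ and its sides to the coordinate directions, in order. A \emph{visit} starts at a time $\sigma_i$ when $X$ is in $2C$, and ends at the next time $\tau_i\leq\infty$ when $X$ is on $\partial(3C)$. We take $\sigma_1$ to be the hitting time of $2C$, and $\sigma_{i+1}$ the first return to $2C$ after $\tau_i$. Let $m=\sum_i\P(\sigma_i<\infty)$.

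During all the visits together, the expected increments of $\tr\langle Z\rangle$ and of the total variation of the finite variation part of $Z$ are $\lesssim n(C)$. If $\tau_i<\infty$, then $|Z_{\tau_i}-Z_{\sigma_i}|\geq1$. So It\^o's formula for $|Z-Z_{\sigma_i}|^2$ gives $\sum_i\P(\tau_i<\infty)\lesssim n(C)$. At most one visit does not end, and in that case $X_\infty\in3C$. Hence $m\lesssim n(C)$. This proves (a), since $m\geq\theta$ when $C$ meets $F$. If $m=0$ the rest is trivial.

Otherwise choose an index $i$ with probability $\P(\sigma_i<\infty)/m$, condition on $\sigma_i<\infty$, and put $Y_t=\pi Z_{(\sigma_i+t)\wedge\tau_i}$. In the filtration shifted by $\sigma_i$, with $i$ known at time $0$, this is a tame semimartingale in $[-3,3]^2$. By the above, $m\,v(Y)\lesssim n(C)$. Let $T$ be the linear part of the affine map from $[-1,1]^2$ back to $\pi C$. Then $|\det T|=|\pi C|/4$ and $\|T^{-1}\|\leq2/\ell(C)$.

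Each point of $\pi(F\cap C)^s$ is, with probability at least $\theta$, within distance $s$ of the projection of some visit. Therefore
$$\theta\,|\pi(F\cap C)^s|\leq m\,|\det T|\;\E\big|\Gamma(Y)^{2s/\ell(C)}\big| ,$$
and (b) follows from Lemma \ref{sausage}.

Let $W=[-2s,2s]^2$, so that $3Q\subset x+W$ for all $x\in Q$, and $T^{-1}W\subset[-1,1]^2$. Every time at which $X\in2C$ belongs to a visit. After a change of variables, the sum in (c) is thus at most
$$s^{-2}\int\det A'\big(2C\cap\pi^{-1}(x+W)\big)\,dx\leq s^{-2}m^2|\det T|^3\int\det A_Y(y+T^{-1}W)\,dy .$$
By Lemma \ref{alex} this is $\lesssim s^2|\det T|\,m^2v(Y)^2$, as required.
\end{proof}

\paragraph{Choosing the cells.}
Let $s\leq r\leq1/4$ be powers of two. An \emph{$(s,r)$-box} is the product of a closed dyadic square of side $s$ in $\R^2$ and of a closed dyadic cube of side $r$ in $\R^{d-2}$. For a finite set $\cB$ of $(s,r)$-boxes, define its \emph{area} and its \emph{weight} by
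$$\alpha(\cB)=s^2\,\#\cB,\qquad w(\cB)=\sum_{B\in\cB}\sqrt{\det A'(3B)} .$$
The sets $3B$ have bounded overlap, so $w(\cB)\lesssim\tr A(\R^d)\lesssim1$. Group the boxes according to their base, use the superadditivity of $\det$, and apply Lemma \ref{cell}(c) to the cell $[-1,1]^d$. This gives $\sum_B\det A'(3B)\lesssim s^2$. By the Cauchy--Schwarz inequality we conclude that
\begin{equation}\label{weight}
w(\cB)\lesssim\min\big(1,\alpha(\cB)^{1/2}\big).
\end{equation}
If $\cB'$ is a set of $(s',r)$-boxes, each contained in a box of $\cB$, then bounded overlap and the superadditivity of $\sqrt{\det}$ give
\begin{equation}\label{refine}
w(\cB')\lesssim w(\cB).
\end{equation}

\begin{lemma}\label{adapt}
Let $0<\kappa\leq1/4$. Each $B\in\cB$ can be covered by cells that have the same factor in $\R^{d-2}$ as $B$, and whose bases have sides between $\kappa^2s$ and $\kappa s$, in such a way that all these cells together satisfy
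$$\sum_C|\pi C|\,n(C)\lesssim w(\cB)+\kappa .$$
\end{lemma}

\begin{proof}
Let $\lambda_1\geq\lambda_2$ be the eigenvalues of $A'(3B)$, and let $\delta=\max(\kappa,\sqrt{\lambda_2/\lambda_1})$, with $\delta=1$ if $\lambda_1=0$. Tile the plane by translates of the rectangle with sides $\kappa s$ and $\delta\kappa s$ along the first and second eigenvectors, and take as bases the tiles that meet $\pi B$. The corresponding sets $3C$ lie in $3B$ and have bounded overlap. Their contribution to the sum is therefore at most a constant times
$$\delta\lambda_1+\frac{\lambda_2}{\delta}+\frac{\kappa^2s^2}{r^2}\tr A(3B)+\kappa s\,\nu(3B)\lesssim\sqrt{\lambda_1\lambda_2}+\kappa\rho(3B).$$
It remains to sum over $B$.
\end{proof}

We now come to the main step. The boxes that it produces are elongated, but only by a power of the logarithm of their size.

\begin{lemma}\label{cover}
For every $b<2$ there are integers $L,M\geq1$, depending only on $b$, with the following property. Let $J$ be a large enough power of two, and put $r_k=2^{-kJ}$ and $s_k=J^{-4M}r_k$. Then $F$ is covered by the boxes of $L$ sets $\cE_1,\dots,\cE_L$, where $\cE_k$ consists of $(s_k,r_k)$-boxes and $\alpha(\cE_k)\lesssim J^{-b}$.
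\end{lemma}

\begin{proof}
Choose $\eta\in(0,1)$ and $M$ with $(1-\eta)(2-2^{1-M})\geq b$, and let $L=1+\lceil4/\eta\rceil$. We always use Lemma \ref{adapt} with $\kappa=J^{-2}$. Put $\Lambda=J^{1-\eta}$, and call a cell \emph{heavy} if $n(C)>\Lambda$ and \emph{light} otherwise. We proceed in rounds. Round $k$ starts from a set $\cB_k$ of $(r_k,r_k)$-boxes and produces $\cE_k$ and $\cB_{k+1}$. For $\cB_1$ we take all the $(r_1,r_1)$-boxes that meet $F$.

\emph{Heavy cells.} We define sets $\cB_{k,j}$ of $(\kappa^{2j}r_k,r_k)$-boxes for $0\leq j\leq M$, starting from $\cB_{k,0}=\cB_k$. For $j<M$, cover each $B\in\cB_{k,j}$ by cells as in Lemma \ref{adapt}, and put in $\cB_{k,j+1}$ the $(\kappa^{2j+2}r_k,r_k)$-boxes contained in $B$ that meet a heavy cell of the cover of $B$. The bases of these cells have sides at least $\kappa^{2j+2}r_k$, so
$$\alpha(\cB_{k,j+1})\lesssim\sum_{C\ \mathrm{heavy}}|\pi C|\lesssim\frac{w(\cB_{k,j})+\kappa}{\Lambda}.$$
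Since $\kappa\leq1/\Lambda$, it follows from \eqref{weight} by induction that $\alpha(\cB_{k,j})\lesssim\Lambda^{-(2-2^{1-j})}$ for $1\leq j\leq M$. Thus $\cE_k=\cB_{k,M}$ has area $\lesssim J^{-b}$.

Let $\cL_k$ be the set of all light cells that appeared in these $M$ steps. The boxes of $\cB_k$ are covered by those of $\cE_k$ together with the cells of $\cL_k$. By \eqref{refine} and Lemma \ref{adapt},
\begin{equation}\label{light}
\sum_{C\in\cL_k}|\pi C|\,n(C)\lesssim w(\cB_k)+\kappa .
\end{equation}

\emph{Light cells.} Write $s=r_{k+1}$. For $C\in\cL_k$ let $\cB(C)$ be the set of $(s,s)$-boxes that meet $F\cap C$, and let $\cB_{k+1}$ be the union of the sets $\cB(C)$. For large $J$ we have $\ell(C)/s\geq J^{-4M}2^J\geq2^{J/2}$, so $3B\subset2C$ for all $B\in\cB(C)$. The bases of these boxes lie in $\pi(F\cap C)^{2s}$. By Lemma \ref{cell}(b), the number of distinct bases $Q$ is $\lesssim s^{-2}|\pi C|\,n(C)/J$. We use the superadditivity of $\sqrt{\det}$ above each base, then the Cauchy--Schwarz inequality and Lemma \ref{cell}(c):
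\begin{align*}
w(\cB(C))&\lesssim\sum_Q\sqrt{\det A'\big(2C\cap\pi^{-1}(3Q)\big)}\\
&\lesssim\Big(\frac{|\pi C|\,n(C)}{s^2J}\Big)^{1/2}\Big(s^2|\pi C|\,n(C)^2\Big)^{1/2}\leq J^{-\eta/2}|\pi C|\,n(C).
\end{align*}
The last inequality holds because $C$ is light. Together with \eqref{light}, this gives
$$w(\cB_{k+1})\lesssim J^{-\eta/2}\big(w(\cB_k)+\kappa\big).$$

After $L-1$ rounds, $F$ is covered by the boxes of $\cE_1,\dots,\cE_{L-1}$ and $\cB_L$, and $w(\cB_L)\lesssim J^{-2}$. Apply Lemma \ref{adapt} once more to $\cB_L$. By Lemma \ref{cell}(a), the resulting cells that meet $F$ satisfy $\sum|\pi C|\lesssim J^{-2}$. Their bases have sides at least $s_L$, so they are covered by a set $\cE_L$ of $(s_L,r_L)$-boxes of area $\lesssim J^{-2}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
We use the averaging argument of the Marstrand--Kaufman projection theorem; for this and for Frostman's lemma see \cite[Chapter 3]{BP}. We may suppose that $0\leq a<b<2$. If $\cH_a(F)>0$, Frostman's lemma gives a probability measure $\mu$ on $F$ for which balls of small radius $t$ have mass $\lesssim t^2\log^a(1/t)$. In this proof constants may also depend on $\mu$.

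Take $L$, $r_k$ and $s_k$ from Lemma \ref{cover}. For a rotation $O$ and $k\leq L$, let $I_k(O)=\sum_B\mu(O^{-1}B)^2$, where the sum is over all $(s_k,r_k)$-boxes. If $Ox$ and $Oy$ lie in a common box, then $|x-y|\leq\sqrt d\,r_k$ and $|\pi O(x-y)|\leq\sqrt2\,s_k$. For a uniformly random $O$ the latter event has probability $\lesssim\min(1,s_k^2/|x-y|^2)$. There are $O(\log J)$ dyadic scales $t$ between $s_k$ and $\sqrt d\,r_k$, and $\log(1/t)\lesssim J$ for each of them. Hence
$$\int I_k(O)\,dO\lesssim\iint_{|x-y|\leq\sqrt d\,r_k}\min\Big(1,\frac{s_k^2}{|x-y|^2}\Big)\,d\mu(x)\,d\mu(y)\lesssim s_k^2J^a\log J .$$
So there is a rotation $O$ such that $I_k(O)\lesssim s_k^2J^a\log J$ for all $k\leq L$. Apply Lemma \ref{cover} to the process $OX$. By the Cauchy--Schwarz inequality,
$$1\leq\sum_{k=1}^L\sum_{B\in\cE_k}\mu(O^{-1}B)\leq\sum_{k=1}^L\big(\alpha(\cE_k)\,s_k^{-2}I_k(O)\big)^{1/2}\lesssim\big(J^{a-b}\log J\big)^{1/2}.$$
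This is absurd for large $J$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{elliptic}]
Now $d=2$, the process $X$ is a $K$-elliptic martingale, and constants may depend on $K$. Fix $q$ with $\max(a,2)<q<2K/(K-1)$, and let $q'=q/(q-1)$, so that $q'>2K/(K+1)$. Astala, Iwaniec and Martin \cite{AIM} proved Pucci's conjecture in the plane. Their theorem gives, for every measurable $H:D_2\to\cA_K$ and every $u\in C^2(\overline{D_2})$ vanishing on $\partial D_2$,
$$\sup|u|\lesssim\|\tr(H\nabla^2u)\|_{q'} .$$
For a smooth $f\geq0$, Pucci's equation $\max_{H\in\cA_K}\tr(H\nabla^2u)=-f$ has a solution $u\in C^2(\overline{D_2})$ with zero boundary values \cite[Chapter 9]{CC}. Choosing a maximizer measurably, we get $\sup|u|\lesssim\|f\|_{q'}$. It\^o's formula for $u(X)$ then yields $\int f\,d\tr A\lesssim\|f\|_{q'}$. Letting $f$ approximate the indicator of $\bigcup_{B\in\cB}3B$, we improve \eqref{weight} to
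\begin{equation}\label{pucci}
w(\cB)\lesssim\alpha(\cB)^{1-1/q}.
\end{equation}

Let $\alpha(s)$ be the total area of the dyadic squares of side $s$ that meet $F$. For $s\leq1/16$, cover these squares by cells using Lemma \ref{adapt} with $\kappa=s$, so that $\ell(C)\geq s^3$. Every dyadic square of side $s^4$ that meets $F$ lies within distance $2s^4$ of $F\cap C$ for one of these cells. By Lemma \ref{cell}(b) and \eqref{pucci},
$$\alpha(s^4)\lesssim\frac{\alpha(s)^{1-1/q}+s}{\log(1/s)} .$$
Thus $y(s)=\alpha(s)\log^q(1/s)$ satisfies $y(s^4)\lesssim y(s)^{1-1/q}+1$, and is bounded along the sequence $s=2^{-4^k}$. As $\alpha$ is monotone,
\begin{equation}\label{minkowski}
\alpha(s)\lesssim\log^{-q}(1/s)
\end{equation}
for all small $s$. It follows that $\cH_q(F)<\infty$, and so $\cH_a(F)=0$.
\end{proof}

\begin{proof}[Proof of the lower bounds]
Since $2K/(K-1)\to2$ as $K\to\infty$, we only need to treat Theorem \ref{elliptic}. The construction resembles the coated sphere assemblages of Hashin and Shtrikman \cite{HS}. Put $\gamma=1-1/K$, so that the hypothesis on $a$ reads $2/a<\gamma$. Fix $R>2$ so large that
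$$g:=(2R^2)^{1/a}<\lambda:=(R/2)^\gamma .$$
Let $r_k=\exp(-c(g^k-1))$, where $c$ is large enough to ensure that $r_k\geq100Rr_{k+1}$ for all $k\geq0$. Constants now depend only on these parameters.

\emph{The set.} The closed unit disc is the only disc of level $0$. In each disc of level $k$ place, in the same pattern, disjoint closed discs of radius $Rr_{k+1}$ that fill at least half of its area. The concentric discs of radius $r_{k+1}$ are the discs of level $k+1$. Let $G$ be the set of points that lie in a disc of every level, and let $\mu$ be the probability measure on $G$ that gives equal masses to the discs of each level. A disc of level $k$ has mass at most $(2R^2)^kr_k^2=g^{ak}r_k^2$. If $r_{k+1}\leq t\leq r_k$ with $k\geq1$, a ball of radius $t$ meets at most $9t^2/r_{k+1}^2$ discs of level $k+1$. Its mass is then at most $9g^{a(k+1)}t^2\lesssim t^2\log^a(1/t)$. Hence $\cH_a(G)>0$.

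\emph{The coefficients.} Since $\log\lambda<\gamma\log R$, there is a smooth non-increasing function $\psi$, equal to $\lambda$ on $[0,1/R]$ and to $1$ on $[1,\infty)$, with $-t\psi'(t)\leq\gamma\psi(t)$. For $|x|=t$, let $S(x)$ be the symmetric matrix with radial eigenvalue $\psi(t)$ and tangential eigenvalue $\psi(t)+t\psi'(t)$. The rows of $S$ are divergence free, and its eigenvalues lie between $\psi/K$ and $\psi$. Start from $S_0=\mathrm{Id}$ on $\R^2$. Given $S_k$, which equals $\lambda^k\,\mathrm{Id}$ on the discs of level $k$, put
$$S_{k+1}(x)=\lambda^kS\Big(\frac{x-z}{Rr_{k+1}}\Big)$$
if $x$ is within distance $Rr_{k+1}$ of the centre $z$ of a disc of level $k+1$, and $S_{k+1}=S_k$ elsewhere. Each $S_n$ is smooth and divergence free, and $H_n=S_n/\tr S_n$ takes values in $\cA_K$. Moreover $S_n\geq K^{-1}\mathrm{Id}$ everywhere, and $S_n\geq K^{-1}\lambda^k\,\mathrm{Id}$ on the discs of level $k\leq n$. Let $X^n$ be the diffusion with generator $\frac12\tr(H_n\nabla^2)$ started from $x_0=(2,0)$.

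\emph{Hitting the discs.} Let $\Delta_0\supset\dots\supset\Delta_n$ be discs of levels $0,\dots,n$. Let $h(x)$ be the probability that the diffusion with this generator, started from $x$, hits $\Delta_n$ before $\partial D_3$. As $S_n$ is divergence free, $\operatorname{div}(S_n\nabla h)=0$ in $D_3\setminus\Delta_n$. Consider the energy
$$e=\int_{D_3}\nabla h\cdot S_n\nabla h ,$$
and let $h_k$ be the mean of $h$ on $\Delta_k$. Average the standard bound $|h(x)-h_k|\lesssim\int_{\Delta_k}|\nabla h(y)|\,|x-y|^{-1}dy$ over $x\in\Delta_{k+1}$, and use the Cauchy--Schwarz inequality. This gives
$$|h_{k+1}-h_k|^2\lesssim\log\frac{r_k}{r_{k+1}}\int_{\Delta_k}|\nabla h|^2\lesssim(g/\lambda)^k\,e .$$
Also $h_0^2\lesssim e$ by Poincar\'e's inequality in $D_3$. Since $h_n=1$ and $g<\lambda$, we get $e\gtrsim1$ uniformly in $n$.

On the annulus $1<|x|<3$ the function $h$ is positive and harmonic in the usual sense, and it vanishes on the outer circle. By Green's formula, the flux of $-\nabla h$ across each circle of this annulus is $e$. So the mean of $h$ on $\partial D_2$ is $e\log(3/2)/(2\pi)$. By Harnack's inequality, $h(x_0)\geq2\theta$ for some $\theta>0$ that depends neither on $n$ nor on $\Delta_n$. As $\tr\langle X^n\rangle_t=t$, the exit time of $D_3$ has mean at most $9$. Therefore $X^n$ hits any given disc of level $n$ by time $9/\theta$ with probability at least $\theta$.

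\emph{The limit.} The brackets $\langle X^n\rangle$ have derivatives in the compact convex set $\cA_K$. The pairs $(X^n,\langle X^n\rangle)$ are thus tight, and a subsequence converges in law to $(X,\langle X\rangle)$ for a $K$-elliptic martingale $X$. Fix $x\in G$, and let $\Delta_k$ be the disc of level $k$ that contains it. The paths that meet $\Delta_k$ by time $9/\theta$ form a closed set. It has probability at least $\theta$ for every $X^n$ with $n\geq k$, and hence for $X$. Letting $k\to\infty$, we see that $X$ hits $x$ with probability at least $\theta$. So $G\subset N(X)$.
\end{proof}

\section{Concluding Remarks}

\paragraph{The critical gauge.} We have not decided whether $\cH_a(N(X))$ can be positive at the critical value of $a$, in either theorem. In the plane, \eqref{weight} says that \eqref{pucci} holds with $q=2$ for every tame semimartingale. So does \eqref{minkowski}, and $N(X)$ is therefore $\sigma$-finite for $\cH_2$. Is this also true when $d\geq3$? A heuristic computation with two independent one-dimensional diffusions, with speed measures concentrated near a Cantor set, suggests a finer statement. For a regular gauge $\varphi$, is the condition $\int_0\varphi(r)^{-1/2}\,dr<\infty$ necessary and sufficient for $N(X)$ to have positive $\varphi$-measure for some $X$?

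\paragraph{Lattice martingales.} For a tame martingale in the unit disc we have $\rho(\R^2)\leq2$, so the constant in \eqref{minkowski} with $q=2$ depends only on $\theta$. Any finite number of steps of a bounded discrete-time martingale can be interpolated by a continuous martingale, by taking conditional expectations in a Brownian filtration. After scaling and stopping, we obtain the following. If a martingale on $\Z^2$ stays within distance $n$ of the origin, then the number of sites that it visits with probability at least $1/2$ is $O(n^2/\log^2n)$, whatever the law of its steps.

\paragraph{Ellipticity in higher dimensions.} The examples that show the sharpness of Theorem \ref{main} in $\R^d$ stay in a plane, and so are degenerate when $d\geq3$. The Gilbarg--Serrin diffusion in $\R^d$ hits the origin only when $K>d-1$, so ellipticity is a stronger constraint there. What is the largest possible Hausdorff dimension of $N(X)$ for a martingale in $\R^d$, $d\geq3$, with ellipticity ratio $K$?

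\begin{thebibliography}{99}

\bibitem{AHR} O.~Angel, M.~Holmes and A.~Ram\'irez. Balanced excited random walk in two dimensions. \emph{Ann. Probab.} 51, 2023.

\bibitem{APV} T.~Antunovi\'c, Y.~Peres and B.~Vermesi. Brownian motion with variable drift can be space filling. \emph{Proc. Amer. Math. Soc.} 139, 2011. arXiv:1003.0228.

\bibitem{AIM} K.~Astala, T.~Iwaniec and G.~Martin. Pucci's conjecture and the Alexandrov inequality for elliptic PDEs in the plane. \emph{J. Reine Angew. Math.} 591, 2006.

\bibitem{BP} C.~J.~Bishop and Y.~Peres. \emph{Fractals in Probability and Analysis}. Cambridge University Press, 2017.

\bibitem{CC} L.~A.~Caffarelli and X.~Cabr\'e. \emph{Fully Nonlinear Elliptic Equations}. American Mathematical Society, 1995.

\bibitem{CG} L.~A.~Caffarelli and C.~E.~Guti\'errez. Properties of the solutions of the linearized Monge--Amp\`ere equation. \emph{Amer. J. Math.} 119, 1997.

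\bibitem{CNS} L.~Caffarelli, L.~Nirenberg and J.~Spruck. The Dirichlet problem for nonlinear second-order elliptic equations. I. Monge--Amp\`ere equation. \emph{Comm. Pure Appl. Math.} 37, 1984.

\bibitem{GS} D.~Gilbarg and J.~Serrin. On isolated singularities of solutions of second order elliptic differential equations. \emph{J. Analyse Math.} 4, 1955/56.

\bibitem{HS} Z.~Hashin and S.~Shtrikman. A variational approach to the theory of the effective magnetic permeability of multiphase materials. \emph{J. Appl. Phys.} 33, 1962.

\bibitem{Kry} N.~V.~Krylov. \emph{Controlled Diffusion Processes}. Springer, 1980.

\bibitem{Le} N.~Q.~Le. Remarks on the Green's function of the linearized Monge--Amp\`ere operator. \emph{Manuscripta Math.} 149, 2016. arXiv:1506.01699.

\bibitem{Levy} P.~L\'evy. Le mouvement brownien plan. \emph{Amer. J. Math.} 62, 1940.

\bibitem{MP} M.~Menshikov and S.~Popov. On range and local time of many-dimensional submartingales. \emph{J. Theoret. Probab.} 27, 2014. arXiv:1201.6089.

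\bibitem{Ser} D.~Serre. Divergence-free positive symmetric tensors and fluid dynamics. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35, 2018.

\end{thebibliography}

\end{document}
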